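# Convergent thimbles for closed holomorphic 1-forms and the Kontsevich–Soibelman comparison conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Soibelman attach a wall-crossing structure to a closed holomorphic 1-form and prove that it is analytic, under an unproved assumption at infinity. We construct the structure without that assumption and prove a stronger property: its Stokes coefficients satisfy one exponential bound in all small sectors, rational or not. We show that the Betti local-to-global isomorphism converges in every direction, which answers their question. We also prove their comparison of isomorphisms conjecture, together with resurgence and Borel summability of the perturbative series. The dimension is arbitrary, and the zeros of the form may be degenerate and non-isolated.

## 1. Introduction

### 1.1 Setting

Let $\overline X$ be a connected compact complex manifold, $D$ a possibly empty simple normal crossing divisor, and $X=\overline X\setminus D$. Let $\alpha\ne0$ be a closed holomorphic 1-form on $X$. Near each point of $D=\{\prod_{i\in I}y_i=0\}$ we require
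$$\alpha=d\Big(h\,y^{-k}+\sum_{i\in I}\kappa_i\log y_i\Big),\qquad h\text{ holomorphic},\quad k\in\mathbb Z_{\ge0}^I .$$
Here either $k\neq0$ and $h(0)\ne0$, or $k=0$ and $\alpha$ is nonzero at the point as a section of $\Omega^1(\log D)$. Let $P$ be the divisor with local equation $y^k$.

This includes all pairs considered in [KS, §3] under the standing hypotheses A1 and A2 of that paper; see [KS, Proposition 3.1.1]. The zero locus $\mathcal Z=\bigsqcup_j\mathcal Z_j$ of $\alpha$ is compact.

Put $\Gamma=H_1(X,\mathcal Z;\mathbb Z)/\mathrm{torsion}$ and $Z(\gamma)=\int_\gamma\alpha$. A direction $\theta$ is *generic* if no nonzero $Z(\gamma)$ lies in $\mathbb Re^{i\theta}$. Let $V_\theta$ be the local Betti homology in direction $\theta$, modulo torsion (see §2). Let $V_\theta^*$ be its complex dual.

### 1.2 Previous results

The main theorem of [KS], Theorem 3.11.1, states that the Stokes automorphisms $A_S$, indexed by sectors $S$, form an analytic wall-crossing structure. For non-compact $X$, both the construction and the theorem depend on an Assumption [KS, §3.8], which is left as Conjecture 3.8.1. The proof deforms $Z$ to a rational central charge. Three problems remain open there:

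1. Does $A_S$ converge when $S$ or $Z$ is irrational (Remark 3.11.2)?
2. Does the Betti local-to-global isomorphism converge in every direction (Question 3.12.2)? The authors indicate a positive answer in dimension at most two for simple zeros, and express doubt in general.
3. Does the comparison of isomorphisms conjecture hold (Conjecture 6.1.1, numbered 4.7.1 in an earlier version)?

The strongest result on the third problem that I know of is due to Shamoto [Sh]. He proves a variant of the conjecture for curves, under a support hypothesis on the periods.

For exact forms, the relation between thimbles and Borel summation goes back to Malgrange [Ma] and Pham [Ph]. Fantini and Fenyes [FF] treat absolutely convergent one-dimensional thimble integrals. For a single real Morse form, exponential growth and integration over unstable manifolds were studied by Pajitnov [Pa] and by Burghelea and Haller [BH].

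### 1.3 Results

**Theorem 1.** *The thimbles of $\alpha$ define a wall-crossing structure as in [KS, §3.10], with no further assumption. There is a constant $C$ with the following property. Let $S$ be any sector of angle at most $\pi/4$: open, closed, half-open, or a ray. Then $A_S=1+\sum_{Z(\gamma)\in S}A_S(\gamma)x^\gamma$ has integer matrix coefficients, and*
$$A_S(\gamma)\ne0\ \Rightarrow\ \|\gamma\|\le C|Z(\gamma)|,\qquad \|A_S(\gamma)\|\le e^{C|Z(\gamma)|}.\tag{1}$$
*The same holds for $A_S^{-1}$. Consequently $A_S$ converges for every strict sector, and the wall-crossing structure is analytic.*

Let $\widehat X$ be the real oriented blow-up of $\overline X$ along $D$. Let $\partial_\varphi$ be the set of boundary points near which $\operatorname{Re}(e^{-i\varphi}\int\alpha)$ is unbounded below. The global Betti cohomology is $H^*(\widehat X,\partial_{\arg t};\rho)$, as in [KS, §3.4], with signs fixed by convergence.

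Fix a space $\mathfrak B$ of smooth closed 1-forms on $\widehat X$, vanishing near $\mathcal Z$, that maps isomorphically onto $H^1(X,\mathcal Z;\mathbb C)$. For a small constant $\epsilon>0$, call $(t,\beta)\in\mathbb C^*\times\mathfrak B$ *$\theta$-admissible* if
$$|t|<\epsilon,\qquad|\arg t-\theta|<\epsilon,\qquad\|\beta\|<\epsilon/|t|.$$
Put $\rho(\gamma)=\exp\int_\gamma(\alpha/t+\beta)$, and use $\rho$ also for the local system of flat sections of $d+\alpha/t+\beta$. For fixed $\arg t$, these characters contain a tube domain of the shape required in Question 3.12.2.

**Theorem 2.** *There is $\epsilon>0$ such that, for all generic $\theta$ and all $\theta$-admissible $(t,\beta)$, pairing with thimbles converges and gives an isomorphism*
$$\operatorname{Per}^\theta:H^*(\widehat X,\partial_{\arg t};\rho)\to V_\theta^*,$$
*holomorphic in $\rho$. After decreasing $\epsilon$, the same holds for both lateral limits at every Stokes direction.*

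Let $\Omega_\alpha^\bullet=\{\omega\in\Omega^\bullet(\log D):\alpha\wedge\omega\in\Omega^\bullet(\log D)\}$, and put
$$H_{dR}=\mathbb H^*(\overline X,(\Omega_\alpha^\bullet[t^{\pm1}],d+\alpha/t)).$$
This is the global de Rham cohomology of [KS, §3.2] with $t$ inverted.

Put $\mathbb K=\mathbb C\{t\}[t^{-1}]$. Following [KS, §§3.11, 6.1], glue the spaces $V_\theta^*$ over a finite cover by sectors, using the Stokes automorphisms at $x^\gamma=e^{-Z(\gamma)/t}$. The sections of moderate growth form a $\mathbb K$-space $H_{WCS}$ of dimension $\operatorname{rk}V_\theta$. Asymptotic expansion identifies its formal completion with local Betti cohomology over $\mathbb C((t))$. The map $\phi_{WCS}$ from this glued bundle to global Betti cohomology is the inverse of the maps in Theorem 2.

**Theorem 3.** *Integration over thimbles gives an isomorphism $H_{dR}\otimes\mathbb K\to H_{WCS}$. It equals $\phi_{WCS}^{-1}\circ RH_{glob}$, and its formal completion is $RH_{loc}\circ\phi_{DR}$. Thus both parts of the comparison of isomorphisms conjecture hold.*

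Here $\phi_{DR}$ is the formal restriction to a neighbourhood of $\mathcal Z$. We use the usual meanings of the Riemann–Hilbert maps. The map $RH_{glob}$ integrates over convergent relative cycles. The map $RH_{loc}$ takes asymptotic expansions of integrals over local thimbles.

**Theorem 4.** *Let $\omega\in H_{dR}$, let $a$ be a local homology class, and let $m$ be a large integer. The asymptotic expansion of $t^{m+1}\operatorname{Per}^\theta(\omega)(a)$ is the termwise Laplace transform of a finite sum $B(z)=\sum z^\lambda(\log z)^lh_{\lambda l}(z)$ with $h_{\lambda l}\in\mathbb C\{z\}$.*

*For every $L$ there is a finite set $E_L\subset Z(\Gamma)$ such that $B$ continues along all paths of length at most $L$ that start near $0$ and avoid $E_L$.*

*There is $C$, independent of the generic direction $\theta$, such that $|B(z)|\le Ce^{C|z|}$ on $-\mathbb R_{>0}e^{i\theta}$ and*
$$t^{m+1}\operatorname{Per}^\theta(\omega)(a)=\int_{-\infty e^{i\theta}}^0e^{z/t}B(z)\,dz\qquad\text{for }\operatorname{Re}(e^{i\theta}/t)>C.$$

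**Scope.** For compact $X$, our thimble classes are exactly those of [KS]. For non-compact $X$, [KS] first cuts $X$ down to a manifold with corners, whose existence is the Assumption. We let thimbles run in $X$ itself, and the theorems refer to these thimbles. We neither use nor prove the Assumption.

**Method.** The obstacle identified in [KS, §3.12] is that gradient thimbles may have more than exponential volume growth, because they pass arbitrarily close to zeros. We do not bound those volumes. Instead, on an abelian cover, we push all other critical values a fixed distance away from the line under the thimble. This deformation is not equivariant, but it preserves the classes of all thimbles and gives uniform estimates.

## 2. Geometric preliminaries

A Hermitian metric on $T_{\overline X}(-\log D)$ gives a complete metric on $X$. All norms, distances and volumes refer to it. Smooth forms on $\widehat X$ are bounded. Constants $C$ may change from line to line. In §§2–5 they do not depend on directions, on critical components, or on $(t,\beta)$, unless indicated.

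**Tubes.** Choose disjoint connected neighbourhoods of the $\mathcal Z_j$ that retract onto them and on which $\mathfrak B$ vanishes. On these, $\alpha=df_j$ with $f_j|_{\mathcal Z_j}=0$.

Start with $r=|\alpha|^2$, and choose a small regular value of $r$ on $f_j^{-1}(0)\setminus\mathcal Z_j$. After an increasing affine change of $r$, and for small $\delta$, we obtain a relatively compact tube
$$U_j=\{r<3,\ |f_j|<\delta\}.$$
It satisfies $\mathcal Z_j\subset\{r<1\}$, and $(f_j,r)$ is a submersion on $\{1\le r\le3,\ |f_j|\le\delta\}$.

On $X\setminus\mathcal Z$ choose real vector fields $R(\lambda)$, real-linear in $\lambda\in\mathbb C$, with $\alpha(R(\lambda))=\lambda$. We require that they preserve $r$ where $r\ge1$ in the tubes. Near $D$ we build them from local sections $\xi$ of $T(-\log D)(-P)$ with $\alpha(\xi)=1$. These choices patch by a partition of unity on $\overline X$.

In the coordinates $\log y_i$, smooth functions on $\overline X$ have bounded derivatives. Hence $R$ and its covariant derivative are bounded outside every neighbourhood of $\mathcal Z$.

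The fields $R$ make $f_j:U_j\to\{|z|<\delta\}$ a fibre bundle away from $0$. This has the following consequence.

**(L)** Let $O$ be a nonempty open convex subset of the disc. If $0\in O$, the inclusion $f_j^{-1}(O)\subset U_j$ is a homotopy equivalence. If $0\notin O$, then $f_j^{-1}(O)$ deformation retracts onto a fibre.

Choose a compactly supported cutoff $\chi_j:U_j\to[0,1]$ equal to $1$ on $\{r\le2,\ |f_j|\le\delta/2\}$. Multiplying $\alpha$ by a large positive constant only rescales $t$. So we may assume
$$\delta\ge100,\qquad|d\chi_j(R(\lambda))|\le|\lambda|/8.$$
Put $N_j=\{r\le1,\ |f_j|\le1/4\}$.

**The cover.** The group $\Lambda=\ker(\Gamma\to H_0(\mathcal Z))$ is a quotient of $H_1(X;\mathbb Z)$. On the corresponding cover $\widetilde X$ write $\alpha=df$ and $e^{-i\theta}f=u_\theta+iv_\theta$.

Each component $s$ of the lifted zero locus has a tube $U_s$, a subset $N_s$, a cutoff $\chi_s$ and a critical value $z_s$. Let $\gamma(s,s')\in\Gamma$ be the class of a path from $s'$ to $s$, so that $Z(\gamma(s,s'))=z_s-z_{s'}$. Define
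$$V_{s,\theta}=H_*(U_s,U_s\cap\{u_\theta<u_\theta(s)\};\mathbb Z).$$
These groups form a local system in $\theta$, which we use to identify nearby directions. The lattice $V_\theta$ is their sum modulo torsion, taking one lift of each $\mathcal Z_j$.

For any function $s\mapsto\sigma(s)\in\mathbb C$ with $|\sigma|\le1$, set
$$f^\sigma=f+4i\sum_s\sigma(s)\chi_s,\qquad R^\sigma=R\circ(df^\sigma\circ R)^{-1}.$$
We have $\|df^\sigma\circ R-1\|\le1/2$. So $f^\sigma$ has the same critical points as $f$, with critical values $z_s+4i\sigma(s)$. Outside $\bigcup N_s$, the fields $R^\sigma$ and their covariant derivatives are bounded uniformly in $\sigma$.

**Lemma 2.1.**

(a) *An integral curve of $R^\sigma(\lambda(\tau))$ of duration $L$, with $|\lambda|\le1$, has diameter at most $C(1+L)$.*

(b) *We have $\|\gamma(s,s')\|\le C(1+\operatorname{dist}(s,s'))$. A ball of radius $L$ meets at most $C(1+L)^{\operatorname{rk}\Gamma}$ critical components.*

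*Proof.* Outside the $N_s$ the speed is bounded. These sets have bounded diameters, and their mutual distances are bounded below. So the curve passes from one of them to a different one at most $CL$ times, which gives (a). For (b), integrate the bounded forms in $\mathfrak B$ along a path, and note that $s'\mapsto\gamma(s,s')$ is injective. ∎

By completeness, such a curve can cease to exist only by approaching a critical component.

## 3. Thimbles

Let $\theta$ be generic. The open ray $z_s-\mathbb R_{>0}e^{i\theta}$ contains no critical value. Represent $a\in V_{s,\theta}$ by a smooth chain in $U_s$ with boundary in a fibre over this ray. Attach the cylinder swept out by that boundary under the flow of $R(-e^{i\theta})$. The result is a locally finite cycle $T_s^\theta(a)$, the *thimble*.

Call two cycles *equivalent* if their difference bounds a locally finite chain on whose support $f$ is proper and stays within bounded distance of the ray. Since $f$ is a trivial fibration over the ray, the equivalence class of $T_s^\theta(a)$ depends only on $a$.

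If $X$ is compact, the Hermitian gradient flow of $u_\theta$ is another trivialization over the ray. Hence these are the classes used in [KS, §3.7] to define the local-to-global map.

**Proposition 3.1.** *Let $|\varphi-\theta|<\pi/2$ and $b<b'\le\infty$. Thimbles give an isomorphism*
$$\bigoplus_{b\le u_\varphi(s)<b'}V_{s,\theta}\longrightarrow H_*(\{u_\varphi<b'\},\{u_\varphi<b\};\mathbb Z).$$
*If $b'-b\le2$ and $b'-b<\delta\cos(\theta-\varphi)$, it is the map induced by the inclusions of the tubes.*

*Proof.* Write $u=u_\varphi$ and $v=v_\varphi$. By (L), the initial chain can be chosen over an arbitrarily small disc about $z_s$. Thus the map is well defined.

Suppose first that $b'-b$ satisfies the two inequalities. Put $Y=\{b-1<u<b'\}$. For $u(s)\in[b-1,b']$ put
$$Y_s=Y\cap U_s\cap\{|v-v(s)|<2\},\qquad K_s=Y_s\cap\{r\le2,\ |v-v(s)|\le1\}.$$
Let $Y'=Y\setminus\bigcup K_s$. Within $Y$, the flow of $R(e^{i\varphi})$ preserves all these sets. The critical points in $Y$ are interior to the $K_s$. By Lemma 2.1, the flow therefore makes $Y'$ and each $Y'\cap Y_s$ a product with the interval $(b-1,b')$. Their homology relative to $\{u<b\}$ vanishes.

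Excision and Mayer–Vietoris identify the target with $\bigoplus H_*(Y_s,Y_s\cap\{u<b\})$. By (L), a summand is $V_{s,\varphi}$ if $b\le u(s)<b'$, and is zero otherwise. A thimble leaves its tube only below level $b$. This proves the thin case.

In general, divide $[b,b')$ into thin layers. Every class in a layer lifts, by thimbles, to a cycle relative to $\{u<b\}$. The long exact sequences of triples therefore break into short exact sequences. Induction proves the claim for finite $b'$, and a direct limit proves it for $b'=\infty$. ∎

## 4. Moving the critical values

Choose homogeneous bases $a_i$ of the local homology groups modulo torsion, transported along $\theta\in[0,2\pi]$.

**Proposition 4.1.** *For generic $\theta$ there are cycles $T_{s,i}$ equivalent to $T_s^\theta(a_i)$ and smooth closed forms $\eta_{s,i}$ on $\widetilde X$. Deck transformations permute them, and they have the following properties.*

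(a) *$T_{s,i}$ consists of a compact chain $c_i\subset U_s$ and a tail swept out by $\partial c_i$ for times $\tau\ge0$. At time $\tau$ the tail is within distance $C(1+\tau)$ of $s$, and*
$$u_\theta-u_\theta(s)=-9-\tau,\qquad|v_\theta-v_\theta(s)|\le4.$$
*The slice at time $\tau$, and the whole chain up to that time, have volume at most $Ce^{C\tau}$.*

(b) *For $x\in\operatorname{supp}\eta_{s,i}$ and $h=u_\theta(x)-u_\theta(s)$,*
$$h\ge-1,\quad|v_\theta(x)-v_\theta(s)|\le5,\quad\operatorname{dist}(x,s)\le C(2+h),\quad|\eta_{s,i}(x)|\le Ce^{C(1+h)}.$$

(c) $\int_{T_{s',i'}}\eta_{s,i}=\delta_{ss'}\delta_{ii'}$.

*Proof.* Normalize $\theta=0$ and $z_s=0$, and write $f=u+iv$.

*Local data.* Let $Q=U_s\cap\{-10<u<3,\ |v|<3\}$. Represent $a_i$ by a chain $c_i$ in $\{r<2,\ \operatorname{dist}(f,[-9,0])<1/2\}$, with boundary over $-9$.

The leftward flow deforms the set
$$Q\cap\big(\{u<-1/2\}\cup\{|v|>1/2\}\cup\{r>3/2\}\big)$$
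into $Q\cap\{u<-1/2\}$. So the dual basis is represented by closed forms $\eta_i$ on $Q$ supported in $\{u\ge-1,\ |v|\le1,\ r\le2\}$. Extend them by zero to $\{u<3\}\subset\widetilde X$.

*The deformation.* Put $\sigma(s)=0$. For $s'\ne s$, put $\sigma(s')=1$ if $v(s')\ge0$, and $\sigma(s')=-1$ otherwise. Consider $f^{\lambda\sigma}$ for $0\le\lambda\le1$. Its real part is $u$.

If $v(s')<v(s'')$, then $\sigma(s')\le\sigma(s'')$, so the two critical values keep distinct imaginary parts. If $v(s')=v(s'')$, genericity gives $u(s')=u(s'')$. Hence no critical value ever lies on the open leftward ray from another one.

The thimbles of $f^{\lambda\sigma}$ from any component therefore form a proper smooth homotopy. Their initial chains can be kept fixed, because $f^{\lambda\sigma}-f$ is constant on those chains. Thus **every** thimble of $f$ is equivalent to the corresponding thimble of $g=f^\sigma$.

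*The cycles.* On $N_{s'}$ with $s'\ne s$ we have $|\operatorname{Im}g|>3$. So the region $\{|\operatorname{Im}g|<2,\ |u|>1/4\}$ misses all the sets $N_{s'}$, including $N_s$. In this region the flow of $R^\sigma(\pm1)$ preserves $\operatorname{Im}g$ and has bounded speed. By Gronwall's inequality, its derivative at time $\tau$ is at most $e^{C\tau}$. Let $T_{s,i}$ be the thimble of $g$ with initial chain $c_i$. This gives (a).

*The forms.* Choose a smooth function $\vartheta$ with bounded derivative, such that $\vartheta(u)=u$ for $u\le1$ and $1\le\vartheta(u)\le\min(u,2)$ for $u\ge1$. On $\{u>1/2,\ |\operatorname{Im}g|<2\}$, let $q$ move a point along the flow of $R^\sigma(-1)$ to level $\vartheta(u)$.

Define $\eta_{s,i}$ to be $q^*\eta_i$ there, $\eta_i$ on $\{u<1\}$, and zero elsewhere. The definitions agree on overlaps. They give a smooth closed form supported in $\{|\operatorname{Im}g|\le1\}$. The flow estimates give (b).

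*Duality.* For $s'=s$, only $c_{i'}$ meets the support of $\eta_{s,i}$, and (c) holds by construction. For $s'\ne s$, the cycle $T_{s',i'}$ is equivalent to a thimble of $f$, and hence to a thimble of $g$ lying in $\{|\operatorname{Im}g|>3\}$. A chain giving an equivalence meets $\operatorname{supp}\eta_{s,i}$ in a compact set. Stokes' theorem shows that the integral is zero.

*Uniformity.* Only the local data could make the constants depend on $\theta$. Consider on the tube the field $R(i\zeta(|f|)f)$, where $\zeta=0$ near $0$ and $\zeta=1$ on $[1/4,\infty)$. Its flow preserves $|f|$, and covers rotation outside $|f|<1/4$. For times in $[0,2\pi]$ it has uniformly bounded derivatives. We use it to transport all local data from one direction to the others. ∎

### Proof of Theorem 1

Let $\theta,\theta'$ be generic with $|\theta-\theta'|\le\pi/3$. Choose $\varphi$ at distance less than $\pi/2$ from both. Proposition 3.1 gives a unique expansion
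$$T_s^{\theta'}(a)=\sum_{s'}T_{s'}^\theta(A_{s's}a),$$
valid in every group $H_*(\widetilde X,\{u_\varphi<b\};\mathbb Z)$.

The function $u_\varphi$ is bounded below on the supports of the dual forms. So, by Proposition 4.1(c), the matrix entries modulo torsion are
$$(A_{s's})_{i'i}=\int_{T^{\theta'}_{s,i}}\eta^\theta_{s',i'}.\tag{2}$$
They are integers and do not depend on $\varphi$. By equivariance they assemble into a series $A^{\theta,\theta'}=\sum_\gamma A^{\theta,\theta'}(\gamma)x^\gamma$, where $\gamma=\gamma(s,s')$. Uniqueness gives $A^{\theta,\theta'}A^{\theta',\theta''}=A^{\theta,\theta''}$.

By Proposition 3.1, a nonzero term has $u_\varphi(s')\le u_\varphi(s)$ for every allowed $\varphi$. Hence $Z(\gamma)$ lies in the closed sector between $\theta$ and $\theta'$. Now apply the thin case with $\varphi=\theta$ to the layer $[u_\theta(s)-1,u_\theta(s)+1)$. It shows that the constant term is the identity, and that all other terms have $|Z(\gamma)|\ge1$.

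Where the two supports in (2) meet, the parameters $\tau$ and $h$ of Proposition 4.1 are at most $C(1+|Z(\gamma)|)$. The volume and norm estimates give the second inequality in (1). The distance estimates and Lemma 2.1(b) give the first. Exchanging $\theta$ and $\theta'$ treats the inverse.

Only finitely many $\gamma$ satisfy both $\|\gamma\|\le C|Z(\gamma)|$ and $|Z(\gamma)|\le L$. By the cocycle identity, each coefficient therefore stabilizes as $\theta$ or $\theta'$ approaches a given direction from one side. These limits define $A_S$ for all the stated sectors. They inherit (1) and the factorization property, so they form a wall-crossing structure. Every strict sector is a finite disjoint union of small sectors, so every $A_S$ converges.

For analyticity we use three facts from [KS2], in the form recalled in [KS, §3.11]:

- The factors of a convergent element with respect to a rational hyperplane are convergent.
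- For a rational central charge, convergence on a rational cyclic cover by sectors is equivalent to analyticity.
- Analyticity is an open and closed condition.

Deform $Z$ slightly to a rational central charge. The new element attached to a small rational sector is a factor of some $A_S$ with respect to two rational hyperplanes. It therefore converges, and analyticity follows. ∎

## 5. Periods of bounded forms

In this section, a *form* is a continuous form with continuous distributional differential. The Poincaré lemma, Stokes' theorem and the homotopy formula hold for such forms by mollification. In particular, these forms compute ordinary cohomology.

**Lemma 5.1.** *Let $Q'$ be an open subset of a manifold $Q$. Suppose that finitely many smooth relative cycles $c_i$ span $H_*(Q,Q';\mathbb C)$. Let $K\subset Q$ and $K'\subset Q'$ be compact. There is $C$ with the following property.*

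*Let $M\ge\varepsilon>0$. Let $\mu$ be a closed form with $|\mu|\le M$ on $Q$, $|\mu|\le\varepsilon$ on $Q'$, and $|\int_{c_i}\mu|\le\varepsilon$ for all $i$. Then there is a form $\nu$ on $Q$ with*
$$|\nu|_K\le CM,\qquad|\mu-d\nu|_K+|\nu|_{K'}\le C\varepsilon.$$

*Proof.* Consider pairs $(x,y)$ of forms on $Q$ and $Q'$, with $d(x,y)=(dx,x|_{Q'}-dy)$. Give them the topology of uniform convergence, with differentials, on compact sets. This Fréchet complex has the finite-dimensional cohomology $H^*(Q,Q')$. So $d$ has closed image and is open onto its image. An exact element thus has a primitive controlled in any prescribed seminorm.

The exact element $d(\mu,0)=(0,\mu|_{Q'})$ is $O(\varepsilon)$ in every seminorm. Choose a primitive $e_1$ that is $O(\varepsilon)$ in a sufficiently large fixed seminorm. Then $(\mu,0)-e_1$ is a cocycle with periods $O(\varepsilon)$. Subtract a combination $e_2=O(\varepsilon)$ of fixed cocycles to make it exact. Openness then gives
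$$(\mu,0)-e_1-e_2=d(\nu_0,\lambda),$$
with $(\nu_0,\lambda)=O(M)$ in a prescribed seminorm.

Thus $\mu-d\nu_0=O(\varepsilon)$ on $K$, and $\nu_0-d\lambda=O(\varepsilon)$ on $K'$. Take $\nu=\nu_0-d(\zeta\lambda)$, where $\zeta$ is a fixed cutoff, compactly supported in $Q'$ and equal to $1$ near $K'$. ∎

Fix a generic $\theta$ and a $\theta$-admissible pair $(t,\beta)$. Put $p=1/|t|$, $u=u_\theta$, $v=v_\theta$ and $\nabla=d+\alpha/t+\beta$. Let $F$ be a primitive of $\alpha/t+\beta$ on $\widetilde X$. Write $\|\omega\|$ for the supremum norm on $X$.

A *bounded cycle* is a linear functional $\ell$ on bounded $\nabla$-closed forms with two properties. It is continuous for $\|\cdot\|$, and $\ell(\nabla\lambda)=0$ whenever $\lambda$ and $\nabla\lambda$ are bounded.

On the supports in Proposition 4.1,
$$\operatorname{Re}(F-F(s))=p\,(u-u(s))+O\big(\epsilon p\,(1+|u-u(s)|)\big).\tag{3}$$
For small $\epsilon$, Proposition 4.1(a) therefore shows that the integrals
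$$\operatorname{Per}_i^\theta(\omega)=\int_{T_{s,i}}e^{F-F(s)}\omega$$
converge absolutely. The boundary terms of truncated tails tend to zero, so these functionals are bounded cycles. They do not depend on the lift $s$. From now on $i$ runs over the basis of all of $V_\theta$, and we write $\operatorname{Per}^\theta(\omega)\in V_\theta^*$.

For the same $(t,\beta)$, thimbles in any generic direction within $\pi/3$ of $\theta$ also give bounded cycles, by the same estimate.

**Proposition 5.2.** *If $\epsilon$ is small, there are bounded $\nabla$-closed forms $\omega^i$ with $\operatorname{Per}^\theta_{i'}(\omega^i)=\delta_{ii'}$ and*
$$|\omega^i(x)|\le C_p\,e^{-p\operatorname{dist}(x,\mathcal Z)/C}.\tag{4}$$
*For every bounded cycle $\ell$ and every bounded $\nabla$-closed form $\omega$,*
$$\ell(\omega)=\sum_i\operatorname{Per}_i^\theta(\omega)\,\ell(\omega^i).\tag{5}$$

*Proof.* Put $\omega^i=\sum_se^{F(s)-F}\eta_{s,i}$, summing over the lifts of the component that carries $a_i$. By (3), Proposition 4.1(b) and Lemma 2.1(b), the sum converges absolutely and locally uniformly, and satisfies (4). It descends to $X$ and is $\nabla$-closed. Proposition 4.1(c) gives its periods.

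For (5), it suffices to prove the following claim.

*If $\|\omega\|\le1$ and all periods of $\omega$ vanish, then $\omega=\omega'+\nabla\lambda$ with $\lambda$ bounded and $\|\omega'\|\le1/2$.*

Indeed, $\omega'$ again has zero periods, so iteration gives $\ell(\omega)=0$. We then apply this to $\omega-\sum_i\operatorname{Per}_i^\theta(\omega)\omega^i$.

Write $\lesssim$ for an inequality up to a factor $Ce^{C\epsilon p}$. In each tube normalize $f$ and $F$ to vanish on $\mathcal Z_j$. Take $Q$ as in §4, and put $Q'=Q\cap\{u<-8\}$. Choose a cutoff $\zeta$ with compact support $K\subset Q$, equal to $1$ near
$$\{r\le2,\ -9\le u\le2,\ |v|\le2\}.$$
Put $K'=K\cap\{u\le-9\}$. These data are transported between directions as in §4, so the constants are uniform.

The form $\mu=e^F\omega$ is closed. It satisfies $|\mu|\lesssim e^{3p}$ on $Q$ and $|\mu|\lesssim e^{-8p}$ on $Q'$. Since the periods vanish, $\int_{c_i}\mu$ is minus the integral over the tail, which is $\lesssim e^{-9p}$. Lemma 5.1 provides $\nu$ with
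$$|\nu|_K\lesssim e^{3p},\qquad|\mu-d\nu|_K+|\nu|_{K'}\lesssim e^{-8p}.$$
In each tube replace $\omega$ by
$$\omega_1=\omega-\nabla(\zeta e^{-F}\nu)=(1-\zeta)\omega+\zeta e^{-F}(\mu-d\nu)-e^{-F}d\zeta\wedge\nu.\tag{6}$$
Then $\|\omega_1\|\lesssim e^{13p}$.

Let $w=\varrho R(-e^{i\theta})$, where $0\le\varrho\le1$ is smooth, vanishes near $\mathcal Z$, and equals $1$ outside $\bigcup N_j$. Let $\Phi_\tau$ be pullback by the flow of $w$, combined with parallel transport for $\nabla$. Put $\omega'=\Phi_{20}\omega_1$. The homotopy formula gives
$$\omega'-\omega_1=\nabla\int_0^{20}\Phi_\tau\iota_w\omega_1\,d\tau,$$
and this primitive is bounded. If $x\in\widetilde X$ flows to $y$ in time $20$, then
$$|\omega'(x)|\lesssim e^{-p(u(x)-u(y))}|\omega_1(y)|.$$

If the trajectory misses every $N_s$, then $u(x)-u(y)=20$. Hence $|\omega'(x)|\lesssim e^{-7p}$.

If it meets $N_s$, it lies entirely in $U_s\cap\{r\le1,\ |v|\le1/4\}$, with $u(x)\ge-1/4$ and $u(y)\le1/4$. In this case (6) gives
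$$|\omega_1(y)|\lesssim e^{-p(8+u(y))}.$$
Indeed, if $u(y)\ge-9$, only the middle term of (6) is present. If $u(y)<-9$, the first term is at most $1$, and the other two vanish unless $y\in K'$. Hence $|\omega'(x)|\lesssim e^{-p(8+u(x))}\le e^{-7p}$.

So $\|\omega'\|\le Ce^{(C\epsilon-7)p}$. Since $p>1/\epsilon$, this is at most $1/2$ for small $\epsilon$. ∎

Apply (5) to a thimble in a generic direction $\theta'$ with $|\theta'-\theta|\le\pi/3$. Using (2), we obtain the exact Stokes formula
$$\operatorname{Per}^{\theta'}(\omega)(a)=\sum_\gamma\rho(\gamma)^{-1}\operatorname{Per}^\theta(\omega)\big(A^{\theta,\theta'}(\gamma)a\big).\tag{7}$$

## 6. Proof of Theorem 2

Put $\varphi=\arg t$, and in this section write $u=u_\varphi$. Near a boundary point, absorb $h$ into a coordinate if $k\ne0$, and set $x_i=-\log|y_i|$. Then
$$u=u'+O(1),\qquad u'=\psi e^{k\cdot x}-\sum_i\kappa_i'x_i.\tag{8}$$
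Here $\psi=\cos(k\cdot\arg y+\varphi)$ and $\kappa_i'=\operatorname{Re}(e^{-i\varphi}\kappa_i)$. The first term is omitted if $k=0$.

Call a component of $D$ *attracting* if it is not in $P$ and has $\kappa_i'>0$. By (8), $\partial_\varphi$ consists of the faces over attracting components, together with the points over $P$ where $\psi\le0$. A *box* will mean a neighbourhood given by $x_i>x_0$, with $x_0$ large, and by small intervals in the other real coordinates.

**Step 1: the period map.** Betti cohomology is computed by forms $\omega$ for which $e^F\omega$ is smooth on the cover of $\widehat X$ and vanishes near $\partial_\varphi$. Away from $\partial_\varphi$, the function $u$ is locally bounded below. Hence these forms are bounded, and $\operatorname{Per}^\theta$ is defined on Betti cohomology.

**Step 2: injectivity.** Let $G\subset\partial_\varphi$ consist of the boundary points at which every component of $D$ is attracting or lies in $P$, with $\psi<0$ over $P$.

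A box about a point of $\partial_\varphi$ meets $G$ in a contractible set. If $\psi=0$ at the point, first move $\psi$ to a negative constant. In every case, what remains is a product of intervals with a nonempty union of coordinate faces through a corner. Similarly, every box meets $X\cup G$ in a contractible set. So $(X\cup G,G)\to(\widehat X,\partial_\varphi)$ is an isomorphism on cohomology with local coefficients.

Betti cohomology is therefore dual to the homology of compact subanalytic chains in $(X\cup G,G)$. On such a chain, near the boundary, (8) gives $|e^F|\le C\prod|y_i|^c$ for some $c>0$. The finite fibres of the coordinate projections of a compact subanalytic set have bounded cardinality. Since $\int_0^1\rho^{c-1}d\rho<\infty$, the chain has finite volume for the weight $|e^F|$.

By completeness, $X$ has an exhaustion by compactly supported cutoffs with bounded gradients. Stokes' theorem with these cutoffs shows that each relative cycle is a bounded cycle. By (5), a Betti class with zero thimble periods pairs to zero with every relative cycle. So it is zero.

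**Step 3: the dimension.** We show that, in each degree, the Betti number is at least the rank of $V_\theta$.

For $\lambda\in\Lambda$ put $u(\lambda)=\operatorname{Re}(e^{-i\varphi}Z(\lambda))$. Let $\mathbb M$ be the module of complex functions on $\Lambda$ that vanish where $u(\lambda)$ is sufficiently negative.

Define a complex of fine sheaves $\mathcal N$ on $\widehat X$. Its sections over $O$ are the smooth forms on the preimage of $O\cap X$ in $\widetilde X$ on whose support $u$ is bounded below, locally on $O$. We claim that $\mathcal N$ resolves the local system $\mathbb M$, extended by zero across $\partial_\varphi$.

The cohomology of a stalk is the direct limit, over boxes $O$ and $b\to-\infty$, of
$$\prod_{\lambda\in\Lambda}H^*(O\cap X,\{u'<b-u(\lambda)\}).\tag{9}$$
The bounded error in (8) does not affect this limit. At interior points we take $u'=0$.

- *Outside $\partial_\varphi$*, the function $u'$ is bounded below and convex in $x$. Its low sublevel sets are empty, and its high sublevel sets are contractible. Positive-degree classes at intermediate levels die when $b$ decreases by a fixed amount. So the limit of (9) is $\mathbb M$ in degree zero.
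- *On an attracting face, or where $\psi<0$*, the function $u'$ decreases to $-\infty$ in one variable $x_i$. All its sublevel sets are contractible, so (9) vanishes.
- *At the remaining points of $\partial_\varphi$*, we have $\psi=0$. Use $\psi\in(-c,c)$ as a coordinate. A sublevel set of $u'$ projects, with intervals as fibres, onto a sublevel set of $-ce^{k\cdot x}-\sum\kappa_i'x_i$. It is contractible by the previous case.

This proves the claim.

Triangulate $(\widehat X,\partial_\varphi)$. The relative chain complex $\mathcal C$ of the cover is finite and free over $\mathbb C[\Lambda]$. A smooth partition of unity subordinate to the open stars gives an equivariant Whitney map $W$ from relative cochains to forms vanishing near $\partial_\varphi$. By the claim,
$$W:\operatorname{Hom}_\Lambda(\mathcal C,\mathbb M)\to\mathcal N(\widehat X)$$
is a quasi-isomorphism.

Let $\mathrm{Nov}$ be the ring of series on $\Lambda$ with finitely many terms above each level of $u$. It is an integral domain containing $\mathbb C[\Lambda]$. A thimble $T$ defines a cycle
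$$\sum_\Delta\Big(\int_TW\Delta^*\Big)\Delta\ \in\ \mathcal C\otimes\mathrm{Nov},\tag{10}$$
where $\Delta$ runs over the lifted simplices not contained in $\partial_\varphi$.

Each $\eta_{s,i}$ is a cocycle of $\mathcal N(\widehat X)$. It is therefore cohomologous to the Whitney form of an $\mathbb M$-valued cocycle. Pair the cycles (10) with these cocycles. Proposition 4.1(c) shows that the thimbles of a basis of $V_\theta$ are linearly independent over $\mathrm{Nov}$ in homology.

Passing to fraction fields, we find that the Betti numbers at a generic character are at least the ranks of $V_\theta$. Upper semicontinuity gives the same inequality at every character. With Step 2, this shows that $\operatorname{Per}^\theta$ is an isomorphism.

**Step 4: holomorphy and lateral limits.** On cochains, $\operatorname{Per}^\theta$ is obtained by evaluating the series (10) at $\rho$. The estimates of §5 give absolute and locally uniform convergence. Thus $\operatorname{Per}^\theta$ is the sum of the formal thimble pairing, and is holomorphic in $\rho$.

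For a Stokes direction, choose a generic $\theta$ within $\epsilon/2$ of it. In (7), let $\theta'$ approach the Stokes direction from either side. By (1), the series and its inverse converge uniformly during this passage to the limit. Both lateral limits are therefore holomorphic isomorphisms. ∎

## 7. De Rham periods

### 7.1 Fixed $t$

Let $H_{dR,t}=\mathbb H^*(\overline X,(\Omega_\alpha^\bullet,d+\alpha/t))$. We compute it by the total Dolbeault complex. This complex is elliptic: after filtering by holomorphic degree, its symbol becomes that of $\bar\partial$. Continuous sections of its bundles are bounded on $X$.

**Proposition 7.1.** *If $\epsilon$ is small and $(t,0)$ is $\theta$-admissible, then $\operatorname{Per}^\theta:H_{dR,t}\to V_\theta^*$ is an isomorphism.*

*Proof.* We use the standard local description of $\Omega_\alpha^\bullet$; compare [KKP]. Near $P$, extend $e=y^k\alpha$ to a frame of $\Omega^1(\log D)$. Let $E^q$ be the $q$-th exterior power of the span of the other frame elements. Then
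$$\Omega_\alpha^q=y^kE^q\oplus e\wedge E^{q-1}.$$
Hence the Serre dual complex is $(\Omega_\alpha^\bullet(P-D),d-\alpha/t)$.

Its subcomplex $\Omega_\alpha^\bullet(-D)$ is quasi-isomorphic to it. Indeed, in the quotient, the component of the differential from the first summand in degree $q$ to the second summand in degree $q+1$ is wedge product with $-\alpha/t$. The operator $d$ contributes nothing to this component, since it preserves divisibility by $y^k$. The component is bijective for every $q$, so the quotient is acyclic.

Every dual class thus has a smooth representative $\omega'$ with $|\omega'|=O(\prod|y_i|)$ near $D$. This form is integrable on $X$. Using cutoffs as in §6, we see that $\omega\mapsto\int_X\omega\wedge\omega'$ is a bounded cycle. Formula (5) and Serre duality give injectivity.

For surjectivity, note that $\prod|y_i|\ge C^{-1}e^{-C\operatorname{dist}(\cdot,\mathcal Z)}$ in each of finitely many charts. By (4), for large $p$ each $\omega^i$ extends by zero to a continuous section of the Dolbeault bundles. The extension is weakly closed, because its cutoffs converge to it uniformly while their $\nabla$-differentials tend to zero.

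Hodge decomposition writes $\omega^i$ as a smooth cocycle plus $\nabla\lambda$. By elliptic regularity, $\lambda\in W^{1,q}$ for all finite $q$. So $\lambda$ is continuous on $\overline X$ and bounded on $X$. The smooth cocycle therefore has the same periods as $\omega^i$. ∎

### 7.2 Proof of Theorem 4

We follow the fibre-integral method of [Ma, Ph]. By linearity, take $a=a_i$, carried by a component $s$, and normalize $z_s=0$. After multiplying by a power of $t$, represent the de Rham class by a polynomial Dolbeault cocycle $\omega(t)=\sum_{l\ge0}t^l\omega_l$. Then $\alpha\wedge\omega_0=0$ and $d\omega_l+\alpha\wedge\omega_{l+1}=0$. For $m\ge1$, the form
$$\Omega_z=\sum_l\frac{(f-z)^{l+m}}{(l+m)!}\,\omega_l$$
is therefore closed, and it vanishes at the points of $f^{-1}(z)$.

Let $c(z)$ be the transport of $a$ to a cycle relative to $f^{-1}(z)$. Define
$$B(z)=\int_{c(z)}\Omega_z.$$
When $z$ changes by $\Delta z$, the added cylinder contributes $O(|\Delta z|^2)$. Since $\Omega_z$ is polynomial in $z$, the function $B$ is holomorphic.

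**Endless continuation.** Transport along a path of length at most $L$ stays within distance $C(1+L)$ of $U_s$, by Lemma 2.1. Only finitely many critical components meet that region. Their critical values form the required set $E_L$.

**Behaviour at zero.** Transport inside $U_s$ defines $B$ on the universal cover of $0<|z|<\delta$. Its monodromy is induced by that of the finite-dimensional local homology.

By Hironaka's theorem, there is a proper modification $\pi:U'\to U_s$, an isomorphism away from $s$, for which $f\circ\pi$ is locally a monomial along its zero fibre. Locally, the field $z\partial_z$ lifts holomorphically to $U'$. Patching gives smooth real fields $R'(\lambda)$ with
$$d(f\circ\pi)(R'(\lambda))=\lambda\,f\circ\pi,$$
which equal $R(\lambda f)$ outside $N_s$.

The map $\pi$ is proper of degree one, so it is surjective on the relevant relative homology with complex coefficients. Lift the class $a$, flow a representative by $R'(\lambda)$ with $\operatorname{Re}\lambda\le0$, and project it back. Gronwall's inequality gives representatives with
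$$c(z)\subset\{|f|\le C|z|\},\qquad\operatorname{vol}c(z)\le C|z|^{-C}\tag{11}$$
as $z\to0$ with bounded argument.

For large $m$ we obtain $B(z)=O(|z|)$. A function with finite-dimensional monodromy and moderate growth has a convergent expansion of the form stated in Theorem 4.

**Asymptotics.** Rotate so that $\theta=0$. For $L>0$, the form
$$\Theta=\int_{-L}^{f}e^{z/t}\Omega_z\,dz=t^{m+1}e^{f/t}\omega(t)-\int_{-\infty}^{-L}e^{z/t}\Omega_z\,dz$$
is closed and vanishes on $f^{-1}(-L)$. Represent $c(-L)$ by $c(-x)$ and its cylinder over $[-L,-x]$. Apply Fubini's theorem and let $x\to0$, using (11). This gives
$$\int_{c(-L)}\Theta=\int_{-L}^0e^{z/t}B(z)\,dz.\tag{12}$$

Put $J^\theta(t)=t^{m+1}\int_{T_{s,i}}e^{f/t}\omega(t)$. By Proposition 4.1(a), it is holomorphic for $\operatorname{Re}(1/t)>C$. For $|\arg t|\le\pi/3$, the tail satisfies $\operatorname{Re}(f/t)\le-(1+\tau)/(2|t|)$. So (12) with $L=9$ gives
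$$J^\theta(t)=\int_{-9}^0e^{z/t}B(z)\,dz+O(e^{-1/(2|t|)}).\tag{13}$$
Watson's lemma gives the stated asymptotic expansion. It is also the expansion of the integral over the local thimble $c_i$. In particular, $J^\theta=O(|t|^2)$ in this sector.

**Summability.** Choose generic directions $\theta''$ close to $\pm\pi/4$. By analytic continuation, (7) expresses $J^\theta$ through the periods in direction $\theta''$ on the whole region
$$\operatorname{Re}(1/t)>C,\qquad\operatorname{Re}(e^{i\theta''}/t)>C.$$
By (1), the matrix in this formula is bounded there once $C$ is large. Apply (13) in the directions $\theta''$. It follows that $J^\theta=O(|t|^2)$ on an entire half-plane $\operatorname{Re}(1/t)>C$, uniformly in $\theta$.

Laplace inversion now gives
$$J^\theta(1/p)=\int_0^\infty e^{-px}\widetilde B(x)\,dx,$$
where $\widetilde B$ is continuous and $|\widetilde B(x)|\le Ce^{Cx}$. It remains to show that $\widetilde B(x)=B(-x)$.

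Fix $L$. By the equivalence in Proposition 4.1, the chain $T_{s,i}-c(-L)$ differs by the boundary of a finite chain from a chain in $\{u\le-L\}$. That chain agrees with $T_{s,i}$ outside a compact set. Its integral is therefore $O(e^{-Lp})$ as $p=1/t\to+\infty$. With (12), this gives
$$\int_0^Le^{p(L-x)}\big(\widetilde B(x)-B(-x)\big)\,dx=O(1)\qquad(p\to+\infty).$$
The left side is entire of exponential type in $p$. It is bounded on both coordinate axes and tends to zero as $p\to-\infty$. By Phragmén–Lindelöf it vanishes identically. Thus $\widetilde B(x)=B(-x)$ on $(0,L]$, for every $L$. ∎

### 7.3 Proof of Theorem 3

By (13), the periods of a class in $H_{dR}$ have moderate growth. By (7) and analytic continuation, they satisfy the gluing relations of $H_{WCS}$. So they define a $\mathbb K$-linear map
$$\operatorname{Per}:H_{dR}\otimes\mathbb K\to H_{WCS}.$$
The module $H_{dR}$ is finitely generated, and its fibre is $H_{dR,t}$ for all but finitely many $t$. By Proposition 7.1, $\operatorname{Per}$ is an isomorphism on fibres for small $t\ne0$. It is thus an injective map between $\mathbb K$-spaces of the same dimension, and so an isomorphism.

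Let $\omega$ be a de Rham cocycle at a small $t$. By Theorem 2, there is a Betti cocycle $\omega'$ with the same thimble periods. By (5), the forms $\omega$ and $\omega'$ have the same integrals over the relative cycles of §6, Step 2. Hence $RH_{glob}(\omega)=[\omega']$, and
$$\operatorname{Per}=\phi_{WCS}^{-1}\circ RH_{glob}.$$
Thus $RH_{glob}$ is an isomorphism that respects the meromorphic structures. This is part 1 of the conjecture.

The formal completion of a section of $H_{WCS}$ is its asymptotic expansion. The tails of our thimbles contribute exponentially small terms, so the expansion of $\operatorname{Per}(\omega)$ is that of the integrals over local thimbles. This is $RH_{loc}(\phi_{DR}\omega)$, which proves part 2. ∎
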